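\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\Sp{\mathbb{S}}
\newcommand\hl{\hat\lambda}
\newcommand\eps{\varepsilon}
\newcommand\lcm{\operatorname{lcm}}
\newcommand\Sq{\operatorname{Sq}}
\newcommand\Top{\mathrm{Top}}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\title[Highly connected manifolds in odd dimensions]{The classification and inertia groups of highly connected manifolds in odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
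\maketitle
\tableofcontents

\section{Introduction}

A closed manifold $P$ of dimension $2n+1$ is said to be highly connected if it is $(n-1)$-connected. Unless we say otherwise, manifolds are smooth and oriented, equivalences preserve orientation, and $n\ge3$. Wall \cite{Wa3} classified these manifolds up to connected sum with homotopy spheres, leaving out dimensions $7$ and $15$. There the classification was begun by Wilkens \cite{Wi1} and finished in Crowley's thesis \cite{Cr}. The main theorem of that thesis also gives a diffeomorphism classification of the rational homology spheres in dimensions $7$ and $15$, and homeomorphism and homotopy classifications in dimension $7$.

To pass from Wall's classification to a smooth one we need the inertia group
$$I(P)=\{\Sigma\in\Theta_{2n+1} : P\#\Sigma\cong P\}.$$
Crowley and Nordstr\"om \cite{CN} classified all $2$-connected $7$-manifolds up to diffeomorphism and indicated the corresponding result in dimension $15$. They disproved the formula for $I(P)$ conjectured by Wilkens \cite{Wi2}, and showed that it becomes true after inserting a factor $\frac12$, $1$ or $2$, for which they had no closed formula. Senger and Zhang \cite{SZ} then found the inertia groups of all $(n-1)$-connected $2n$-manifolds. They pointed to the computation of $I(P)$ as the step which remains in odd dimensions.

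In this paper we give the smooth, topological and homotopy classifications of highly connected manifolds in every dimension $8j-1$, with no restriction on their homology. We also compute $I(P)$ in closed form in every odd dimension other than $9$, $17$, $19$ and $21$.

Suppose first that $P$ has dimension $8j-1$. Let $G=H^{4j}(P)$, let $b$ be the linking form on the torsion subgroup $TG$, and let $\beta\in G$ be the primary obstruction to stable parallelizability. Put
$$\rho=\begin{cases}2&j=1,2,\\ 1&j>2,\end{cases}\qquad \eps=2\rho^2 .$$
We describe the quadratic linking families of \cite{Cr} as follows. A {\em quadratic linking family} is a triple $Q=(G,q,\gamma)$, where $G$ is a finitely generated abelian group, $\gamma\in G$, and $q:TG\to\Q/\Z$ satisfies $q(-z)=q(z)$ and $q(z+z')=q(z)+q(z')+b(z,z')$ for a nonsingular linking form $b$. An isomorphism $\theta:G\to G'$ is an {\em isometry} onto $(G',q',\gamma')$ if the element $a=\theta\gamma-\gamma'$ satisfies
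$$\rho a=0\qquad\text{and}\qquad q(z)=q'(\theta z)+b'(a,\theta z)\quad\text{for all } z\in TG.$$
The manifold $P$ has a family $Q(P)$ with $\rho\gamma=\beta$. With $B_j$ the $j$th Bernoulli number, and $a_j$ equal to $2$ for odd $j$ and $1$ for even $j$, set
$$m={\rm denom}(B_j/4j),\qquad N=a_j2^{2j-2}(2^{2j-1}-1)\,{\rm num}(B_j/4j).$$
Thus $(m,N)=(24,2),(240,28),(504,992),\dots$. For $u\in G$ let $Q_u=(G,q,\gamma+\frac m\rho u)$. In Section \ref{secsmooth} we define a function $\mu_P$ on a subset of $G$, which extends the generalised Eells--Kuiper invariant of \cite{CN} to all $j$. We say that an equivalence $f$ {\em induces} the isomorphism $(f^*)^{-1}$ on $H^{4j}$.

\begin{thm}\label{thmA}
Let $j\ge1$, let $P_0$ and $P_1$ be highly connected $(8j-1)$-manifolds, and let $\theta:H^{4j}(P_0)\to H^{4j}(P_1)$ be an isomorphism. Then $\theta$ is induced by
\begin{enumerate}
\item a diffeomorphism if and only if it is an isometry $Q(P_0)\to Q(P_1)$ and $\mu_{P_1}\circ\theta=\mu_{P_0}$,
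\item a homotopy equivalence if and only if it is an isometry $Q(P_0)\to Q(P_1)_u$ for some $u$,
\item a homeomorphism, or equivalently a $PL$-homeomorphism, if and only if it is an isometry $Q(P_0)\to Q(P_1)_u$ for some $u$ with $Nu=0$.
\end{enumerate}
\end{thm}

We turn to inertia groups. For $i\ge1$ the function $z\mapsto iq(z)$ is additive on $TG[i]=\{z: iz=0\}$. It is zero for odd $i$ and is $\frac i2b(z,z)$ for even $i$. So there is a unique class $c_i\in TG/iTG\subset G/iG$, depending only on $b$, with $b(c_i,z)=iq(z)$ for all $z\in TG[i]$. Define
\begin{align*}
d_o&=\lcm\{r\ge1 : l\beta\equiv0 \bmod rl^2G \text{ for some } l\ge1\},\\
d_w&=\lcm\{r\ge1 : l\beta\equiv c_{rl^2} \bmod rl^2G \text{ for some } l\ge1\},\\
R&=\lcm(\eps,\,d_o,\,2d_w),
\end{align*}
where the least common multiple of an infinite set is $0$. The number $d_o$ is the one in Wilkens' conjecture, and $d_w$ supplies the correction. Let $\Sigma_Q\in\Theta_{8j-1}$ be the boundary of the plumbing of two $D^{4j}$-bundles over $S^{4j}$, each with Euler number zero and stable class $\rho$ times a generator. For even $n\ge12$ we define in Section \ref{secother} a class $\varphi(P)\in H^{n+1}(P;\Z/2)$, dual to the Kervaire form of $P\times[0,1]$. For $n=6$ we put $\varphi(P)=0$.

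\begin{thm}\label{thmB}
Let $P$ be a highly connected $(2n+1)$-manifold, where $n\ne4,8,9,10$.
\begin{enumerate}
\item If $n\equiv3 \bmod 4$, then $I(P)$ is generated by $(R/\eps)\Sigma_Q$.
\item If $n\equiv1 \bmod 4$, then $I(P)=0$.
\item If $n$ is even, then $I(P)=bP_{2n+2}$ if $\varphi(P)\neq0$, and $I(P)=0$ if $\varphi(P)=0$.
\end{enumerate}
\end{thm}

In dimensions $7$ and $15$ we can also remove the hypothesis of smoothness.

\begin{thm}\label{thmC}
Let $j=1$ or $2$. A highly connected topological $(8j-1)$-manifold $M$ determines a quadratic linking family $Q^{\Top}(M)$ on $G=H^{4j}(M)$ and a class $o(M)\in G/2jG$. Every such pair occurs. An isomorphism of cohomology groups is induced by a homeomorphism if and only if it is an isometry of the families and preserves $o$.
\end{thm}

\begin{Remark}
For $j=1,2$, Theorem \ref{thmA}(1) is due to Crowley and Nordstr\"om, and our proof adapts their construction. Parts (2) and (3) are in \cite{Cr} for $j=1$. For earlier work on sphere bundles over spheres see \cite{CE}, and see \cite{RM} and the references there. Theorem \ref{thmB}(1) is new already in dimension $7$.
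\end{Remark}

\begin{Remark}\label{rem23}
The sphere $\Sigma_Q$ is known. It generates $bP_{8j}$ for $j=1,2$, and its $bP$-component in general was computed in \cite{St2,KR}. By \cite{BHS,BS} it lies in $bP_{8j}$ except when $j=3$, where it has order two modulo $bP_{24}$. So in Theorem \ref{thmB} we have $I(P)\not\subset bP_{2n+2}$ exactly when $P$ has dimension $23$ and $R\equiv2\bmod4$. The same exception shows that the sphere called $\Sigma_P$ in \cite{Cr} is not unique in dimension $23$. We do not use its uniqueness.
\end{Remark}

\begin{Remark}
For $n>232$ the inclusion $I(P)\subset bP_{2n+2}$, and with it Theorem \ref{thmB}(2), follows from the work of Stolz \cite{St1} and Burklund, Hahn and Senger \cite{BHS} on boundaries of highly connected manifolds; see also \cite{Ab}. Brown and Steer \cite{BrS} found the Kervaire sphere in the inertia group of a Stiefel manifold, and De Sapio \cite{DS} studied the stably parallelizable case. The class $\varphi$ is a version of Wall's invariant $\hat\phi$ in \cite{Wa3}. We do not determine $I(P)$ for $n=4,8,9,10$.
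\end{Remark}

The paper is arranged as follows. Section \ref{secprelim} collects what we need about handlebodies. Section \ref{secalg} is purely algebraic: there we use Gauss sums to derive the formula for $R$. In Section \ref{secsmooth} we prove Theorems \ref{thmA}(1) and \ref{thmB}(1). Section \ref{secother} contains the rest of the proof of Theorem \ref{thmB}, and is independent of the other sections. In Section \ref{sechom} we finish the proof of Theorem \ref{thmA}, prove Theorem \ref{thmC}, and apply the results to $S^7$-bundles over $S^8$.

\section{Preliminaries}\label{secprelim}

\subsection{Quadratic functions and linking families}
Fix $j$. A {\em quadratic function} $\kappa=(H,\lambda,\alpha)$ consists of a finitely generated free abelian group, a symmetric bilinear form on it, and an element $\alpha\in H^*$. If $\rho=1$ we require $\lambda$ to be even. If $\rho=2$ we require $\lambda(v,v)\equiv\alpha(v)\bmod2$ for all $v$.

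Let $G$ be the cokernel of the adjoint $\hl:H\to H^*$, write $[x]\in G$ for the class of $x\in H^*$, and put $\beta=[\alpha]$. If $[x]$ and $[y]$ are torsion and $\hl(v)=rx$ with $r\ne0$, put $\lambda^{-1}(x,y)=y(v)/r$. Modulo $\Z$ this is the linking form $b$. The class $\beta$ is divisible by $\rho$. Choose $\gamma=[x]$ with $\rho\gamma=\beta$, and set
\begin{equation}\label{eqq}
q([z])=\begin{cases}\frac12\lambda^{-1}(z,z)&\rho=1,\\[2pt] \frac12\lambda^{-1}(z,\,z+\alpha-2x)&\rho=2.\end{cases}
\end{equation}
This defines a family $\delta(\kappa)=(G,q,\gamma)$. The identity of $G$ is an isometry between the triples given by different choices of $\gamma$, and we identify these triples. For $\rho=2$, the family in the sense of \cite{Cr} assigns to a projection $p:G\to TG$ the function $q+b(p\gamma,\cdot)$, and the two notions of isometry agree.

\begin{Theorem}[{\cite{Wa2}, \cite[Chapter 3]{Cr}}]\label{thmstable}
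Every quadratic linking family is isometric to $\delta(H,\lambda,\rho y)$ for some even $\lambda$ and some $y\in H^*$. Every isometry $\delta(\kappa_0)\to\delta(\kappa_1)$ is induced by an isometry $\kappa_0\oplus\nu_0\cong\kappa_1\oplus\nu_1$ with $\nu_0$ and $\nu_1$ nonsingular.
\end{Theorem}

\subsection{Handlebodies and their boundaries}
A {\em handlebody} is an even-dimensional disc with handles of the middle index attached. A handlebody $L$ of dimension $8j$ has a quadratic function $\kappa(L)$, made up of its intersection form and its stable tangential invariant. We write $\sigma$ for the signature. If $\kappa(L)$ is nonsingular, then $\partial L$ is a homotopy sphere, and we put $\alpha^2=\lambda^{-1}(\alpha,\alpha)$.

\begin{Theorem}\label{thmhandle}
The following hold for handlebodies of dimension $8j$.
\begin{enumerate}
\item {\rm(Wall \cite{Wa1})} Every quadratic function $\kappa$ is that of a handlebody $L(\kappa)$, and every isometry of quadratic functions is realized by a diffeomorphism.
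\item {\rm(Wall \cite{Wa1}; see also \cite{KR})} If $\kappa(V)$ is nonsingular and $\sigma(V)=0$, then $\eps$ divides $\alpha^2$ and $\partial V=(\alpha^2/\eps)\Sigma_Q$.
\item {\rm(Wilkens \cite[Theorem 3.2]{Wi1})} A diffeomorphism $\partial L_0\to\partial L_1$ extends to a diffeomorphism $L_0\natural V_0\to L_1\natural V_1$, for some handlebodies $V_0$ and $V_1$ whose boundaries are standard spheres.
\item {\rm(\cite{Wa3}, \cite[Chapter 2]{Cr})} For each highly connected $(8j-1)$-manifold $P$ there are a handlebody $L$ and a homotopy sphere $\Sigma$ with $\partial L=P\#\Sigma$.
\end{enumerate}
\end{Theorem}

We call $(L,\Sigma)$ as in (4) a {\em filling} of $P$ if $\sigma(L)=0$ when $\rho=2$, and if $0\le\sigma(L)<8$ when $\rho=1$. Fillings exist, since we may add handlebodies with form $\pm\langle1\rangle$ or $\pm E_8$ respectively. By definition $Q(P)=\delta(\kappa(L))$.

\section{Stable algebra of quadratic functions and Gauss sums}\label{secalg}

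\subsection{The function $g_\kappa$}
Let $\kappa=(H,\lambda,\alpha)$ be a quadratic function. Let $d$ be the largest integer dividing $\beta$ in $G/TG$, and put
$$S=\{k\in G:\beta-dk\in TG\},\qquad \tilde d=\lcm(\eps,2d).$$
If $\beta$ is torsion we take $d=\tilde d=0$ and $S=\{0\}$. Following \cite{CN}, define
$$g_\kappa:S\to\Q/\tilde d\Z,\qquad g_\kappa([x])=\lambda^{-1}(\alpha-dx,\alpha-dx).$$
Replacing $x$ by $x+\hl(v)$ changes the right hand side by
$$-2d\bigl(\alpha(v)-dx(v)-\tfrac d2\lambda(v,v)\bigr).$$
The bracket is an integer, and it is even when $\rho=2$ and $d\equiv2\bmod4$. Hence $g_\kappa$ is well defined. It is natural for isometries of quadratic functions, and for nonsingular $\nu$ we have
\begin{equation}\label{eqadd}
g_{\kappa\oplus\nu}=g_\kappa+\alpha^2(\nu).
\end{equation}
So by Theorem \ref{thmstable}, $g_\kappa\circ\theta-g_\kappa$ is constant for each self-isometry $\theta$ of $\delta(\kappa)$. The purpose of this section is to find which constants occur.

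\begin{Theorem}\label{thmR}
Let $\Delta\in\Q$. There is a self-isometry $\theta$ of $\delta(\kappa)$ with $g_\kappa\circ\theta=g_\kappa+\Delta$ if and only if $\Delta\in R\Z$.
\end{Theorem}

If $\beta$ is torsion then $R=0$ and there is nothing to prove, so let $d>0$. By Theorem \ref{thmstable} and \eqref{eqadd} we may assume that $\lambda$ is even, $\alpha=\rho y$ and $\gamma=[y]$. Put $e=d/\rho$. For $k=[x]\in S$ put
$$\gamma_k=\gamma-ek\in TG,\qquad h(k)=\frac1{2e}\lambda^{-1}(y-ex,y-ex)\in\Q/\Z .$$
Expanding shows that $h$ is well defined and that
\begin{equation}\label{eqh}
h(k+t)=h(k)+eq(t)-b(\gamma_k,t)\qquad(t\in TG).
\end{equation}
Let $\omega=\eps e/\tilde d$. This is $2$ if $\rho=2$ and $e$ is even, and $1$ otherwise. We have
$$g_\kappa/\tilde d=\omega h\qquad\text{and}\qquad \omega(e+1)\equiv0\bmod\rho.$$

\subsection{Gauss sums}
Gauss sums were used to classify linking forms in \cite{KK}, and sums over tensor products with lattices were studied by Deloup \cite{De}. We need a version which also sees $h$.

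A {\em test} $(F,v,w)$ consists of a symmetric integer $s\times s$ matrix $F$ and vectors $v,w\in\Z^s$ with
$$Fw=ev\qquad\text{and}\qquad v_i\equiv F_{ii}\bmod\rho.$$
Its {\em weight} is $c=v\cdot w$. Since $c\equiv w^TFw=ec\bmod\rho$, the weight is divisible by $\omega$. Write $\chi(x)=\exp(2\pi\sqrt{-1}\,x)$, and set
$$q_F(z)=\sum_iF_{ii}q(z_i)+\sum_{i<i'}F_{ii'}b(z_i,z_{i'}),\qquad
\Gamma(k)=\sum_{z\in TG^s}\chi\Bigl(q_F(z)+\sum_iv_ib(\gamma_k,z_i)\Bigr).$$
Substitute $z_i+w_it$ for $z_i$ in $\Gamma(k+t)$. The terms $e\,v_ib(t,z_i)$ cancel, and we obtain
$$\Gamma(k+t)=\chi\bigl(c\,b(\gamma_k,t)-ce\,q(t)\bigr)\,\Gamma(k).$$
Therefore, by \eqref{eqh}, the number $Z(F,v,w)=\chi(c\,h(k))\Gamma(k)$ does not depend on $k$.

\begin{Lemma}\label{lemfourier}
There is a self-isometry $\theta$ with $g_\kappa\circ\theta=g_\kappa+\Delta$ if and only if
\begin{equation}\label{eqstar}
c\Delta/\eps e\in\Z\quad\text{for every test with } Z(F,v,w)\ne0 .
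\end{equation}
\end{Lemma}

\begin{proof}
Let $\theta$ be such an isometry and $a=\theta\gamma-\gamma$. The exponent of the term $z$ of $\Gamma(k)$ differs from that of the term $\theta z$ of $\Gamma(\theta k)$ by $\sum(F_{ii}+v_i)b(a,\theta z_i)=0$. So $\Gamma(\theta k)=\Gamma(k)$. As $\omega$ divides $c$, computing $Z$ at $k$ and at $\theta k$ gives $Z=\chi(c\Delta/\eps e)Z$. This proves \eqref{eqstar}.

Conversely assume \eqref{eqstar}, and choose $s$ so that $TG$ can be generated by $s$ elements. Let $\Psi_\Delta$ be the map from $S\times TG^s$ to a product of copies of $\Q/\Z$ with coordinates
$$\omega\bigl(h(k)+\Delta/\eps e\bigr),\qquad q(z_i)+b(\gamma_k,z_i),\qquad \rho\, b(\gamma_k,z_i),\qquad b(z_i,z_{i'})\quad(i<i').$$
An integer combination of the coordinates of $\Psi_0$ has the form
$$c\,h(k)+q_F(z)+\sum v_ib(\gamma_k,z_i),\qquad\text{with } \omega\mid c \text{ and } v_i\equiv F_{ii}\bmod\rho.$$
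Apply $\chi$ and sum over $S\times TG^s$, writing $k=k_0+t$. By \eqref{eqh} the result is the number $Z$ of the test
$$\left(\begin{pmatrix}ce&-ev^T\\-ev&F\end{pmatrix},\ \begin{pmatrix}-c\\ v\end{pmatrix},\ \begin{pmatrix}-1\\0\end{pmatrix}\right),$$
which has weight $c$. The corresponding sum for $\Psi_\Delta$ is $\chi(c\Delta/\eps e)Z$, and this equals $Z$ by \eqref{eqstar}. Both maps take values in a finite subgroup, so by Fourier inversion they take each value equally often.

Choose $k\in S$ and generators $z_1,\dots,z_s$ of $TG$. Then $\Psi_\Delta(k,z)=\Psi_0(k',z')$ for some $(k',z')$. We have $b(z_i,z_{i'})=b(z'_i,z'_{i'})$ for all $i$ and $i'$, since $b(z_i,z_i)=2q(z_i)$ is a combination of the coordinates. As $b$ is nonsingular, each relation among the $z_i'$ holds among the $z_i$. So $z'_i\mapsto z_i$ maps a subgroup of $TG$ onto $TG$, and it must be an automorphism. Its inverse $A$ preserves $b$ and satisfies
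\begin{equation}\label{eqA}
q(t)+b(\gamma_k,t)=q(At)+b(\gamma_{k'},At),\qquad \rho A\gamma_k=\rho\gamma_{k'} .
\end{equation}
Since $k$ is primitive modulo torsion and $k'-k\in TG$, we can extend $A$ to an automorphism $\theta$ of $G$ with $\theta k=k'$. Then $\theta\gamma-\gamma=A\gamma_k-\gamma_{k'}$, and \eqref{eqA} says that $\theta$ is an isometry. Finally, the first coordinate gives $g_\kappa(\theta k)=g_\kappa(k)+\Delta$, and $g_\kappa\circ\theta-g_\kappa$ is constant.
\end{proof}

\subsection{Proof of Theorem \ref{thmR}}
It remains to show that \eqref{eqstar} holds exactly when $\Delta\in R\Z$. We use two standard facts. A Gauss sum is nonzero if and only if its exponent vanishes on the radical of the associated bilinear form, as one sees by multiplying the sum by its conjugate. Also, $iTG$ is the annihilator of $TG[i]$ under $b$. Since $\beta=dk+\rho\gamma_k$ and $2c_i=0$, it follows that for $c'\in\{0,c_i\}$ we have
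\begin{equation}\label{eqcrit}
l\beta\equiv c'\bmod iG\iff i\mid ld\ \text{ and }\ b(c'+l\rho\gamma_k,\cdot)=0\text{ on }TG[i].
\end{equation}

Suppose that \eqref{eqstar} holds. The test $((1),1,e)$ shows that $\eps\mid\Delta$. Let $i=rl^2$. If $l\beta\equiv0\bmod iG$, then by \eqref{eqcrit}
$$F=\begin{pmatrix}0&i\\ i&0\end{pmatrix},\qquad v=(\rho l,\rho l),\qquad w=(ld/i,ld/i)$$
is a test with $Z\ne0$. Its weight is $\eps e/r$, so $r\mid\Delta$. If $l\beta\equiv c_i\bmod iG$ and $i$ is even, then $((i),\rho l,ld/i)$ is a test with $Z\neq0$ and weight $\eps e/2r$, so $2r\mid\Delta$. If $i$ is odd then $c_i=0$ and $r$ is odd, so $2r\mid\Delta$ by the previous cases. Thus $\Delta\in R\Z$.

For the converse, take a test with $Z\ne0$ and a prime $p$. We show that $cR/\eps e\in\Z_{(p)}$. The sum $\Gamma(k)$ is a product over the primary parts of $TG$, and the factor at $p$ is unchanged by a change of basis over $\Z_{(p)}$. Over this ring $F$ is an orthogonal sum of blocks
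$$(0),\qquad (ui),\qquad\text{and, if } p=2,\quad iU,$$
where $i$ is a power of $p$, $u$ is a unit, and $U$ is an even unimodular $2\times2$ matrix. The conditions defining a test pass to the blocks, the weight is additive, and each block has nonzero Gauss sum. So we may assume that $F$ is a single block and $v\ne0$. Then $F\ne0$ because $Fw=ev$, and $c/\eps e=v^TF^{-1}v/\eps$.

Let $F=(ui)$. If $i=1$ we use $\eps\mid R$. Otherwise $v=\rho u'l$, with $u'$ a unit and $l$ a power of $p$, and $c/\eps e$ is a unit times $l^2/2i$. If $i\mid l^2$ we use $2\mid R$. If not, write $i=rl^2$. The equation $Fw=ev$ gives $i\mid ld$. As the Gauss sum is nonzero,
$$u\,b(c_i,z)+u'\,b(l\rho\gamma_k,z)=0\qquad\text{for } z\in TG[i].$$
The units may be omitted here, because $2c_i=0$ and $c_i=0$ for odd $p$. By \eqref{eqcrit}, $r\mid d_w$. So $2r\mid R$, as required.

Let $p=2$ and $F=iU$. Then $v=\rho l v'$, with $l$ a power of $2$ and $v'$ primitive. Since $U^{-1}$ is even, $c/\eps e\in(l^2/i)\Z_{(2)}$, and we may again assume that $i=rl^2$. As before $i\mid ld$. The radical is $TG[i]^2$ and $q_F$ vanishes on it, so $b(l\rho\gamma_k,\cdot)$ vanishes on $TG[i]$. By \eqref{eqcrit}, $r\mid d_o$, and so $r\mid R$. \qed

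\begin{Example}
Let $G=\Z\oplus\Z/2^a$ with $a\ge1$ and $b(1,1)=2^{-a}$, so that $c_{2^a}=2^{a-1}$. For $\beta=(2^a,0)$ we get $R=\lcm(\eps,2^a)$. For the less divisible class $\beta=(2^a,2^{a-1})$ we get $d_w=2^a$ and $R=\lcm(\eps,2^{a+1})$. Compare the counterexamples to Wilkens' conjecture in \cite{CN}.
\end{Example}

\section{Smooth classification of the manifolds $P$}\label{secsmooth}

In this section $P$ has dimension $8j-1$.

\begin{Definition}
Let $(L,\Sigma)$ be a filling of $P$. Define
$$\mu_P:S\to\frac{\Q\oplus\Theta_{8j-1}}{\bigl\langle(\eps,\Sigma_Q),\,(\tilde d,0)\bigr\rangle},\qquad \mu_P(k)=\bigl(g_{\kappa(L)}(k),\Sigma\bigr).$$
\end{Definition}

\begin{Lemma}\label{leminv}
Both $Q(P)$ and $\mu_P$ are independent of the filling and are preserved by diffeomorphisms.
\end{Lemma}

\begin{proof}
Let $f:P_0\to P_1$ be a diffeomorphism inducing $\theta$, and let $(L_i,\Sigma_i)$ be fillings. Glue $L_0$ to $-L_1$ by $f$ along the complement of a disc in $P_0$. The result $V$ is $(4j-1)$-connected and has boundary $\Sigma_0-\Sigma_1$, so it is a handlebody. Now $f$ gives a diffeomorphism $\partial L_0\to\partial(L_1\natural V)$. By Theorem \ref{thmhandle}(3), $\theta$ is induced by an isometry
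$$\kappa(L_0\natural V_0)\cong\kappa(L_1\natural V\natural V_1).$$
In particular $\theta$ is an isometry of families.

Put $V'=V\natural V_1\natural-V_0$. Its signature is $\sigma(L_0)-\sigma(L_1)$. This is zero by our normalization, since it is divisible by $8$ when $\rho=1$. With $a=\alpha^2(V')$, equation \eqref{eqadd} and Theorem \ref{thmhandle}(2) give
$$g_{\kappa(L_0)}-g_{\kappa(L_1)}\circ\theta=a,\qquad \Sigma_0-\Sigma_1=(a/\eps)\Sigma_Q .$$
Hence $\mu_{P_0}=\mu_{P_1}\circ\theta$. Taking $f$ to be the identity proves the first assertion.
\end{proof}

It follows from the definition that
\begin{equation}\label{eqsum}
\mu_{P\#\Sigma}=\mu_P-(0,\Sigma),
\end{equation}
and that $(0,\Sigma)$ is zero in the target exactly when $\Sigma$ is a multiple of $(\tilde d/\eps)\Sigma_Q$.

\begin{Lemma}\label{lemshear}
If $\Sigma$ is a multiple of $(\tilde d/\eps)\Sigma_Q$, there is a diffeomorphism $P\to P\#\Sigma$ inducing the identity of $G$.
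\end{Lemma}

\begin{proof}
The spheres with this property form a subgroup. Let $\kappa$ be the quadratic function of a filling. As $G/TG$ is dual to $\ker\hl$, there is $v\in\ker\hl$ with $\alpha(v)=d$. Let $\nu$ be a nonsingular quadratic function with basis $v_1,v_2,\dots$, and let $\nu'$ be obtained from it by adding $d$ to the value of the linear form on $v_1$. The map which sends $v_1$ to $v_1+v$, and fixes $H$ and the other $v_i$, is an isometry $\kappa\oplus\nu'\to\kappa\oplus\nu$. It induces the identity of $G$. By Theorem \ref{thmhandle}(1) and (2), our subgroup contains
$$\partial L(\nu')-\partial L(\nu)=\frac{\alpha^2(\nu')-\alpha^2(\nu)}{\eps}\,\Sigma_Q .$$
For the hyperbolic plane with linear form $(0,\rho)$, the numerator is $2\rho d$. This suffices if $\rho=1$. If $\rho=2$ we may also take $\langle1\rangle$ with linear form $1$. The numerator is then $d^2+2d$, and $\gcd(4d,d^2+2d)=\tilde d$.
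\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(1)]
The conditions are necessary by Lemma \ref{leminv}. If they hold, Theorems \ref{thmstable} and \ref{thmhandle}(1) give a homotopy sphere $\Sigma$ and a diffeomorphism $P_0\#\Sigma\to P_1$ inducing $\theta$. Then $\mu_{P_0\#\Sigma}=\mu_{P_1}\circ\theta=\mu_{P_0}$. By \eqref{eqsum} and Lemma \ref{lemshear} there is a diffeomorphism $P_0\to P_0\#\Sigma$ inducing the identity. The composite induces $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(1)]
By Theorem \ref{thmA}(1) and \eqref{eqsum}, $\Sigma\in I(P)$ if and only if $\mu_P\circ\theta=\mu_P-(0,\Sigma)$ for some self-isometry $\theta$ of $Q(P)$. By Theorem \ref{thmR}, this means that $(\Delta,\Sigma)$ is zero in the target of $\mu_P$ for some $\Delta\in R\Z$. The same theorem, applied to the identity, shows that $\tilde d\in R\Z$. So the condition is that $\Sigma=a\Sigma_Q$ for some integer $a$ with $a\eps\in R\Z$.
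\end{proof}

\section{Inertia groups in the remaining odd dimensions}\label{secother}

Until Section \ref{sectori} we assume that $n\ge12$ and $n\not\equiv3\bmod4$. Cohomology has coefficients in $\F_2$. Let $BO\langle l\rangle$ be the $(l-1)$-connected cover of $BO$, let $M_l$ be its Thom spectrum, let $Y_l=\tau_{\ge l}ko$, and let $\Sp$ be the sphere spectrum. Put $n'=4\lfloor n/4\rfloor$, and let $n''\ge10$ be the largest integer less than $n'$ with $\pi_{n''}(BO)\ne0$. Our main input from homotopy theory is the following.

\begin{Theorem}[Senger and Zhang {\cite[\S1]{SZ}}]\label{thmSZ}
For $l\ge10$ the kernel of $\pi_{2l}(\Sp)\to\pi_{2l}(M_l)$ is the image of $J$.
\end{Theorem}

We also use Stong's calculations \cite{Sg}. The module $H^*(Y_l)$ over the Steenrod algebra $\mathcal A$ is cyclic, and it is a shift of $\mathcal A/\mathcal A\Sq^3$ when $l\equiv2\bmod8$. Let $a$ be the number of integers $0<i<l$ with $\pi_i(BO)\ne0$. Then in positive degrees below $2^a$ the Stiefel--Whitney classes of $BO\langle l\rangle$ vanish, and its cohomology is generated by the bottom class as an algebra over $\mathcal A$. For $l=n''$ we have $2^a>n'+8$. So, with $U$ the Thom class of $M_{n''}$,
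\begin{equation}\label{eqstong}
\Sq^iU=0\ \text{ and }\ H^i(M_{n''})\to H^i(M_{n'})\text{ is zero},\qquad 0<i\le n'+8 .
\end{equation}

\subsection{Highly connected bordism}
Let $Y$ be one of the $ko$-modules $Y_l$ or $\Sigma^lH\F_2$, with $l\ge n'$. Map $B=\Omega^\infty Y$ to $BO\langle n'\rangle$ by the covering map or the constant map respectively, and let $MB$ be the Thom spectrum. The orientation $M_{n''}\to ko$ and the module structure give a map $M_{n''}\wedge B\to Y$. The unit and the Thom diagonal give maps
$$\Sigma^\infty B\longrightarrow M_{n''}\wedge B\longleftarrow MB/\Sp .$$
Taking fibres over $Y$, we obtain
$$D(Y)\longrightarrow E(Y)\longleftarrow A(Y).$$
We write $A_l=A(Y_l)$. This spectrum, and the idea of comparing it with the quadratic construction $D_2Y=(Y\wedge Y)_{h\Sigma_2}$, come from Stolz \cite{St1}. For any $(l-1)$-connected spectrum $Y$, the fibre $D(Y)$ of $\Sigma^\infty\Omega^\infty Y\to Y$ has a natural map to $D_2Y$, which is a homology isomorphism in degrees below $3l-1$ (see \cite{Ku} and \cite[\S3]{SZ}).

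\begin{Lemma}\label{lemcompare}
In degrees at most $2n'+7$, the maps from $H^*(E(Y))$ to $H^*(D(Y))$ and to $H^*(A(Y))$ are onto and have the same kernel. So in this range there is a natural isomorphism of $\mathcal A$-modules $H^*(A(Y))\cong H^*(D_2Y)$.
\end{Lemma}

\begin{proof}
Work in degrees at most $2n'+8$, and write
$$H^*(M_{n''}\wedge B)=\bigl(U\otimes\tilde H^*(B)\bigr)\oplus I,\qquad I=H^{>0}(M_{n''})\otimes\tilde H^*(B).$$
Since $H^*(Y)$ is cyclic, \eqref{eqstong} shows that it maps into the first summand. This summand maps isomorphically to both $\tilde H^*(B)$ and $H^*(MB/\Sp)$. By \eqref{eqstong} again, $I$ maps to zero in both. Comparing the three long exact sequences, we see that both maps are onto, and that each has as kernel the image of $I$.
\end{proof}

Consider a map $\Sigma Z\to B$. Trivializing the bundle over the cone on $Z$ identifies the Thom spectrum of $\Sigma Z$, modulo $\Sp$, with $\Sigma^\infty\Sigma Z$. Its map to $Y$ then becomes the adjoint of the given map. Taking $\Sigma Z$ to be a sphere, we obtain a splitting
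\begin{equation}\label{eqsplit}
\pi_*(M_l/\Sp)=\pi_*(A_l)\oplus\mathcal J_*,\qquad \mathcal J_*\cong\pi_*(Y_l).
\end{equation}
The elements of $\mathcal J_*$ are represented by discs with framed boundary. So the boundary map $\partial$ to $\pi_{*-1}(\Sp)$ restricts on $\mathcal J_*$ to the $J$-homomorphism, up to sign. The summand $\mathcal J_*$ is preserved by lowering $l$ and by composition with the Hopf maps $\eta$ and $\nu$.

\begin{Lemma}\label{lemext}
The group $\pi_{2n+2}(A_n)$ is a finite $2$-group. Its image in $\pi_{2n+2}(A_{n'})$ lies in $\eta\cdot\pi_{2n'+1}(A_{n'})$ if $n=n'$, lies in $\nu\cdot\pi_{2n'+1}(A_{n'})$ if $n=n'+1$, and is zero if $n=n'+2$.
\end{Lemma}

\begin{proof}
Taking $\Sigma Z=\Sigma\Omega B$ above gives a map $\Sigma D(\Sigma^{-1}Y_n)\to A_n$ whose cofibre has the homology of the pair $(B,\Sigma\Omega B)$. The fibre of $\Sigma\Omega B\to B$ is $\Omega B*\Omega B$, so through degree $2n+2$ this is the homology of $Y_n\wedge Y_n$. Now invert $2$. If $4\nmid n$, then $Y_n$ has no homology below degree $n+2$. If $4\mid n$, it has the homology of $S^n$ below degree $n+4$, and $D_2S^{n-1}$ is acyclic. So through degree $2n+2$ the spectrum $A_n[\frac12]$ has the homology of a point or of $S^{2n}[\frac12]$. The first assertion follows.

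If $n\equiv5,6\bmod8$, then $Y_n=Y_{n'+4}$, and $\pi_{2n+2}(A_n)=0$ by Lemma \ref{lemcompare}. So we may assume that $n=n'$ or $8\mid n'$.

The spectrum $D_2Y_{n'}$ contains the union of $D_2S^{n'}=\Sigma^{n'}\mathbb{R}P^\infty_{n'}$ and $S^{n'}\wedge Y_{n'}$ along their bottom cells, with quotient $D_2(Y_{n'}/S^{n'})$. Hence, by Lemma \ref{lemcompare} and the periodicity of binomial coefficients,
$$H^*(A_{n'})\cong\Sigma^{n'}H^*(Y_{n'})\oplus\Sigma^{2n'}\tilde H^*(\mathbb{R}P^\infty)$$
as $\mathcal A$-modules through degree $2n'+3$, and through degree $2n'+7$ if $8\mid n'$. We number the stems of the Adams spectral sequence of $A_{n'}$ from $2n'$. The second summand contributes the well known classes
$$\begin{array}{c|cccccc}
\text{stem}&1&2&3&4&5&6\\ \hline
&z_1&h_1z_1&z_3,\ h_0z_3,\ h_0^2z_3&h_2z_1&\text{none}&h_2z_3
\end{array}$$
where $z_1$ and $z_3$ have filtration zero. The first contributes an $h_0$-tower in stem $0$. If $8\mid n'$, it also contributes $h_1$, $h_1^2$, and a tower in stem $4$ starting in filtration $3$. This describes $E_2$ through stem $2$, and through stem $6$ if $8\mid n'$.

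The classes in stem $1$ are killed by $h_0$, so they cannot support differentials into the tower. The classes in stem $2$ are their $h_1$-multiples. This settles the case $n=n'$. In stem $4$, the nonzero elements of filtration at least $2$ have infinite order. So a nonzero element of $2$-power order is $\nu$ times an element detected by $z_1$, which settles $n=n'+1$.

Let $n=n'+2$. Both maps $Y_n\to Y_{n-1}\to Y_{n'}$ are zero in cohomology, and so are the induced maps of quadratic constructions. By Lemma \ref{lemcompare}, both maps $A_n\to A_{n-1}\to A_{n'}$ are zero in cohomology through degree $2n+3$. The image of $\pi_{2n+2}(A_n)$ therefore has filtration at least $2$ in stem $6$, and it vanishes.
\end{proof}

\subsection{Kervaire forms}
Let $n$ be even, and let $\Sigma_K$ be the Kervaire sphere, which generates $bP_{2n+2}$. Put $\mathbf H=\Sigma^{n+1}H\F_2$. By Lemma \ref{lemcompare} we can choose $\zeta\in H^{2n+2}(E(\mathbf H))$ restricting to the nonzero bottom class of $D(\mathbf H)$. Let $W$ be a compact $(2n+2)$-manifold with a $BO\langle n'\rangle$-structure on its normal bundle. A class $y\in H^{n+1}(W,\partial W)$ defines an element
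$$[W,y]\in\pi_{2n+2}\bigl(M_{n''}\wedge K(\Z/2,n+1)\bigr)=\pi_{2n+2}(E(\mathbf H)),$$
and we put $\Phi_W(y)=\langle\zeta,[W,y]\rangle$. By \eqref{eqstong} this does not depend on the choice of $\zeta$.

Since $\zeta$ detects the generator of $\pi^s_{2n+2}(K(\Z/2,n+1))=\Z/2$, this is a generalized Kervaire form in the sense of Brown \cite{Bw}. It satisfies
$$\Phi_W(y+y')=\Phi_W(y)+\Phi_W(y')+y\cdot y',$$
and its value is unchanged if $W$ is enlarged and $y$ is extended by zero. When $\partial W$ is empty or a homotopy sphere, let $K(W)$ be its Arf invariant. Then $K$ is additive, is a bordism invariant of closed manifolds, and is the usual Kervaire invariant on framed manifolds.

\begin{Proposition}\label{propbdry}
Let $n\ge12$ and $n\not\equiv3\bmod4$. Let $W$ be a compact $BO\langle n\rangle$-manifold of dimension $2n+2$ whose boundary is a homotopy sphere. Then $\partial W\in bP_{2n+2}$. If $n$ is even, then $\partial W=K(W)\Sigma_K$.
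\end{Proposition}

\begin{proof}
By Theorem \ref{thmSZ}, each element of $\pi_{2n'+1}(M_{n'}/\Sp)$ is congruent modulo $\mathcal J_*$ to the class of a closed manifold. Combining this with \eqref{eqsplit} and Lemma \ref{lemext} gives the following statement.
\begin{itemize}
\item[($\dagger$)] Modulo $\mathcal J_*$, the image in $\pi_{2n+2}(M_{n'}/\Sp)$ of an element of $\pi_{2n+2}(M_n/\Sp)$ is $\eta[M]$, $\nu[M]$ or $0$, according as $n-n'$ is $0$, $1$ or $2$. Here $M$ is a closed $BO\langle n'\rangle$-manifold.
\end{itemize}
Frame $\partial W$ and apply ($\dagger$) to $W$. The class of $\partial W$ in $\pi_{2n+1}(\Sp)$ then lies in the image of $J$, so $\partial W\in bP_{2n+2}$ by \cite{KM}.

Let $n$ be even. We may assume that $\Sigma_K\ne0$, so that $K$ vanishes on closed framed manifolds. We can close up $W$ with a framed manifold, so it suffices to show that $K(X)=0$ for each closed $BO\langle n\rangle$-manifold $X$. The group $\pi_{2n+2}(BO)$ is $0$ or $\Z/2$, and $J$ is injective on it \cite{Ad}. So when ($\dagger$) is applied to $X$, the term in $\mathcal J_*$ vanishes. Thus, up to framed manifolds, the class of $X$ in $\pi_{2n+2}(M_{n'})$ is $0$ or $\eta[M]=[S^1\times M]$. The subspace $H^{n+1}(M)\subset H^{n+1}(S^1\times M)$ has half the dimension. On it $\Phi(y)=\langle\zeta,\eta[M,y]\rangle=0$, because multiples of $\eta$ have zero Hurewicz image. Hence $K(X)=0$.
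\end{proof}

\begin{Lemma}\label{lemX}
Let $n$ be even. There is a closed, stably parallelizable, $(n-1)$-connected $(2n+2)$-manifold $X$ with $H_n(X;\Z)=\Z/2$ and $\Phi_X(\Sq^1\iota)=1$, where $\iota$ generates $H^n(X)$. If $n\equiv2\bmod8$, there is also such an $X$ whose stable normal bundle is instead nontrivial on the generator of $\pi_n(X)$.
\end{Lemma}

\begin{proof}
Take $Y=\Sigma^nH\F_2$ in the first case and $Y=Y_n$ in the second. In degrees $n$, $n+1$ and $n+2$ the mod $2$ homology of $Y$ has basis $x_0,x_1,x_2$, with
$$\Sq^1_*x_1=x_0,\qquad \Sq^2_*x_2=x_0,\qquad \Sq^1_*x_2=0.$$
By the Cartan formula, the image $\xi$ of $x_1\otimes x_1+x_0\otimes x_2$ in $H_{2n+2}(D_2Y;\F_2)$ is killed by $\Sq^1_*$ and $\Sq^2_*$. So it defines a class of filtration zero in the Adams spectral sequence of $A(Y)$.

Write $e_i$ for the class of degree $2n+i$ in $D_2S^n$. The classes $e_0$, $x_0x_1$, $e_1$, $e_2$ span a subcomodule of $H_*(D_2Y;\F_2)$ which contains everything in degrees at most $2n+1$. As $n$ is even, $\Sq^1_*(x_0x_1)=e_0$ and $\Sq^1_*e_2=e_1$. So this subcomodule is an extension of the homologies of two mod $2$ Moore spectra, with bottom cells in degrees $2n$ and $2n+1$. Therefore $E_2$ vanishes in total degree $2n+1$ and filtration at least $2$, and $\xi$ detects an element of $\pi_{2n+2}(A(Y))$.

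The boundary of this element in $\pi_{2n+1}(\Sp)$ is zero. This is clear in the first case, and follows from Lemma \ref{lemext} in the second. So the element is represented by a closed $B$-manifold $X$, and by surgery we may make $X\to B$ an $(n+1)$-connected map. The $ko$-module map $\Sq^1\iota:Y\to\mathbf H$ sends $x_0$ to zero and $x_1$ to the bottom class. Hence it sends $\xi$ to the bottom class of $D_2\mathbf H$. By the naturality of $D\to E$ we get $\Phi_X(\Sq^1\iota)=1$.
\end{proof}

A highly connected $(2n+1)$-manifold $P$ has a unique $BO\langle n\rangle$-structure. Identify $H^n(P)$ with $H^{n+1}(P\times[0,1],P\times\{0,1\})$. Products vanish on this group, so $\Phi_{P\times[0,1]}$ is linear.

\begin{Definition}
The class $\varphi(P)\in H^{n+1}(P)$ is defined by $\langle x\cup\varphi(P),[P]\rangle=\Phi_{P\times[0,1]}(x)$ for all $x\in H^n(P)$.
\end{Definition}

\subsection{Mapping tori}\label{sectori}
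By a {\em punctured torus} of $P$ we mean a compact oriented manifold $T$, with $\partial T$ a homotopy sphere, which contains $P$ as a hypersurface and has the following property: cutting $T$ along $P$ and coning off $\partial T$ gives a simply connected homology cobordism from $P$ to itself. Up to homotopy the $(n-1)$-skeleton of $T$ is a circle, so $T$ admits a $BO\langle n\rangle$-structure.

If $\Sigma\in I(P)$, then $\Sigma$ bounds a punctured torus. To obtain one, take the usual cobordism from $P\sqcup\Sigma$ to $P\#\Sigma$, and glue $P\#\Sigma$ to $P$ by a diffeomorphism.

\begin{Lemma}\label{lemtorus}
Let $n\ge12$ be even, and let $T$ be a punctured torus of $P$. If $y\in H^{n+1}(T)$ restricts to $\varphi(P)$, then $K(T)=\Phi_T(y)$.
\end{Lemma}

\begin{proof}
By the Wang sequence, the image $\Lambda$ of $H^n(P)$ in $H^{n+1}(T)$ is its own orthogonal complement. For $x\in\Lambda$ we have $\Phi_T(x)=x\cdot y$. So the sum of $(-1)^{\Phi_T}$ over a coset of $\Lambda$ vanishes, except for the coset $y+\Lambda$, where it is $(-1)^{\Phi_T(y)}|\Lambda|$. The sign of the total sum is $(-1)^{K(T)}$.
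\end{proof}

We shall also use the following consequence of the $h$-cobordism theorem. Let $W$ be a simply connected cobordism from $P$ to a simply connected manifold $P'$, with $H_i(W,P;\Z)=0$ for $i\ne n+1$. Let $V\subset W$ be a handlebody with nonsingular intersection form, such that $H_{n+1}(V;\Z)\to H_{n+1}(W,P;\Z)$ is an isomorphism. Deleting $V$ and a tube joining it to $P'$ leaves an $h$-cobordism, so
\begin{equation}\label{eqhcob}
P'\cong P\#\partial V .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmB}(2) and (3)]
Let $\Sigma\in I(P)$ bound the punctured torus $T$. Then $\Sigma\in bP_{2n+2}$. For $n\ge12$ this is Proposition \ref{propbdry}. For $n=5,6$ we have $\pi_n(BO)=\pi_{n+1}(BO)=0$, so surgery turns $T$ into a parallelizable handlebody. As $bP_{14}=0$, the case $n=6$ is complete.

Let $n\equiv1\bmod4$. Then $T$ is spin, has signature zero, and has no cohomology in positive degrees divisible by $4$. By Brumfiel's splitting \cite{Bru}, an element of $bP_{2n+2}$ is zero if it bounds a spin manifold whose signature and decomposable Pontryagin numbers vanish. This proves (2).

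Let $n\ge12$ be even. If $\varphi=\varphi(P)$ is zero, then $K(T)=0$ by Lemma \ref{lemtorus}, and $\Sigma=0$ by Proposition \ref{propbdry}. It remains to show that $\Sigma_K\in I(P)$ when $\varphi\ne0$. In the rest of the proof homology is integral.

{\em Case 1: $\langle\varphi,z\rangle=1$ for some $z\in H_{n+1}(P)$.} Represent $z$ by an embedded sphere in $P\times[0,1]$. Let $V$ be the plumbing of a copy of its normal disc bundle with the tangent disc bundle of $S^{n+1}$, and call the cores $v$ and $v'$. The form $\Phi_V$ takes the value $1$ on the dual of $v$, by the choice of $z$. It takes the value $1$ on the dual of $v'$, as in Kervaire's plumbing. So $K(V)=1$ and $\partial V=\Sigma_K$.

In $W=(P\times[0,1])\natural V$, the class $v-z$ is represented by an embedded sphere with trivial normal bundle which meets $v'$ once. A neighbourhood of these two spheres is a handlebody whose boundary is the standard sphere. Applying \eqref{eqhcob} to it gives $P\#\Sigma_K\cong P$.

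{\em Case 2: $\varphi$ vanishes on $H_{n+1}(P)$.} Put $G=H_n(P)$. Then $\varphi$ is a nonzero element of ${\rm Ext}(G,\F_2)=H^{n+1}(K(G,n))$. So it has nonzero restriction to the subgroup generated by some $t\in G$ of order two. If the stable normal bundle is nontrivial on $t$, then $n\equiv2\bmod8$. Hence we can choose $X$ as in Lemma \ref{lemX}, so that its normal bundle on the generator $x\in H_n(X)$ agrees with that of $P$ on $t$. Map $X$ to $K(G,n)$ by $x\mapsto t$. Then $\varphi$ pulls back to $\Sq^1\iota$.

Let $W$ be obtained from $(P\times[0,1])\#X$ by surgery on an $n$-sphere representing $x-t$. The $BO\langle n\rangle$-structure and the map to $K(G,n)$ extend over the trace of the surgery. Both ends $P_0$ and $P_1$ of $W$ induce isomorphisms on $H_n$. By duality $H_*(W,P_i)$ is free and concentrated in degree $n+1$, and we have exact sequences
$$0\to H_{n+1}(P_i)\to H_{n+1}(W)\to H_{n+1}(W,P_i)\to0 .$$
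For $z\in H_{n+1}(P)$, the cylinder $z\times[0,1]$ has intersection number zero with the torsion class $x-t$. Its two ends are therefore homologous in $W$, and the two subgroups $H_{n+1}(P_i)$ coincide. By duality the intersection form is nonsingular on a complement of this subgroup. Since $W$ is $(n-1)$-connected, a basis of the complement is represented by spheres. So the complement is carried by an embedded handlebody $V$, as in \cite{Wa1}. By \eqref{eqhcob}, $\partial V\in I(P)$.

Finally, identify the two ends of $W$ to form a closed manifold $\hat W$. Over $BO\langle n\rangle\times K(G,n)$ it is bordant to $\partial(D^2\times P)\sqcup X$. Thus $\Phi_{\hat W}(\varphi)=\Phi_X(\Sq^1\iota)=1$. The class $\varphi$ vanishes on the $n$-connected manifold $V$. So it comes from the punctured torus $T=\hat W-{\rm int}\,V$, and $\Phi_T(\varphi)=1$. By Lemma \ref{lemtorus} and Proposition \ref{propbdry}, $\partial V=-\partial T=\Sigma_K$.
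\end{proof}

\section{Classification up to homeomorphism and homotopy}\label{sechom}

We return to dimension $8j-1$. Adding a homotopy sphere does not change the $PL$ type, so we may assume that each smooth $P$ is the boundary of a handlebody $L$.

\subsection{Topological bundles and surgery}
Let $\Pi=\pi_{4j}(B\Top)$. Let $\mathbf x,\mathbf y\in\Pi$ be the images of generators of the infinite cyclic groups $\pi_{4j}(BO)$ and $\pi_{4j}(G/\Top)$. There is an exact sequence
$$0\to\Z\mathbf y\to\Pi\to\pi^s_{4j-1}\to0,$$
and the image of $\mathbf x$ generates a direct summand $\Z/m$ of $\pi^s_{4j-1}$, namely the image of $J$. For a suitable sign of $\mathbf y$, there is $\xi\in\pi_{4j}(G/O)$ mapping to $m$ times the generator of $\pi_{4j}(BO)$ and to $N$ times that of $\pi_{4j}(G/\Top)$; see \cite{KM,Bru,KiSi}. Consequently $\Pi_0=\langle\mathbf x,\mathbf y\rangle$ has the single defining relation $m\mathbf x=N\mathbf y$. Put
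$$g=\gcd(m,N),\qquad m'=m/g,\qquad N'=N/g.$$

\begin{Lemma}\label{lemsummand}
The subgroup $\Pi_0$ is a direct summand of $\Pi$, and $\Pi_0=\Pi$ for $j=1,2$.
\end{Lemma}

\begin{proof}
For $j=1,2$ the homomorphism $J$ is onto. For $j>2$, Brumfiel \cite[Lemma 4.5]{Bru} shows that $\mathbf x$ and $\mathbf y$ map to coprime integers in $\Pi/{\rm torsion}\cong\Z$, the image of $\mathbf y$ being the odd part of $m$. So $m'$ is odd and $g$ is a power of $2$. The torsion subgroup of $\Pi_0$ is cyclic of order $g$, generated by $m'\mathbf x-N'\mathbf y$. The composite $\Pi\to\pi^s_{4j-1}\to\Z/m\to\Z/g$ sends this element to the unit $m'$. Hence the resulting map $\Pi\to\Z\oplus\Z/g$ restricts to an isomorphism on $\Pi_0$.
\end{proof}

We recall some surgery theory \cite{Wa4,KiSi}. The odd homotopy groups of $G/\Top$ vanish, so
$$[L,G/\Top]=H^{4j}(L)\qquad\text{and}\qquad[P,G/\Top]=H^{4j}(P).$$
By the $\pi$-$\pi$ theorem, every smooth or topological normal invariant of $L$ comes from a homotopy equivalence of pairs $(L',\partial L')\to(L,P)$. A topological homotopy structure on the closed simply connected manifold $P$ is determined by its normal invariant $u$, and we denote it by $P[u]\to P$. It bounds the structure $L[\tilde u]\to L$, for any lift $\tilde u\in H^{4j}(L)$ of $u$. We fix signs so that the stable tangent bundle of $L[\tilde u]$ has class $\alpha\mathbf x+\tilde u\mathbf y\in H^{4j}(L;\Pi)$.

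\begin{Lemma}\label{lemrealize}
An isometry $\theta:Q(P_0)\to Q(P_1)_u$ is induced by a homotopy equivalence $P_0\to P_1$ whose topological normal invariant is $Nu$.
\end{Lemma}

\begin{proof}
Realize the smooth normal invariant $\tilde u\otimes\xi\in H^{4j}(L_1;\pi_{4j}(G/O))$ by $L'\to L_1$. Then $L'$ is a handlebody with quadratic function $(H_1,\lambda_1,\alpha_1+m\tilde u)$, so $Q(\partial L')=Q(P_1)_u$ by \eqref{eqq}. The topological normal invariant of $\partial L'\to P_1$ is $Nu$. By Theorems \ref{thmstable} and \ref{thmhandle}(1), $\theta$ is induced by a $PL$-homeomorphism $P_0\to\partial L'$. We take the composite.
\end{proof}

\subsection{Gluing along homotopy equivalences}
Let $L_0$ and $L_1$ be compact $(4j-1)$-connected topological $8j$-manifolds with highly connected boundaries. Let $f:\partial L_0\to\partial L_1$ be a homotopy equivalence inducing $\theta$. Then $X=L_0\cup_f-L_1$ is a $(4j-1)$-connected Poincar\'e complex. The inverse of its Spivak fibration has a primary class in $H^{4j}(X;\pi^s_{4j-1})$. The middle Wu class of $X$ is the image of this class under the mod $2$ Hopf invariant. So for $j>2$ the intersection form of $X$ is even. For $j=1,2$ we have $\pi^s_{4j-1}=\Z/m$, and every integral lift of the primary class is characteristic.

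\begin{Lemma}\label{lemglue}
Let $a\in H^{4j}(X)$, and suppose that $a$ is characteristic if $j=1,2$. Then $\theta$ is an isometry $\delta(H_0,\lambda_0,a|_{L_0})\to\delta(H_1,\lambda_1,a|_{L_1})$.
\end{Lemma}

\begin{proof}
Identify the two groups $H^{4j}(\partial L_i)$ by $\theta$, and call them $G$. By the Mayer--Vietoris sequence $H^{4j}(X)\to G$ is onto. If $z,z'\in H^{4j}(X)$ have torsion images in $G$, then rationally they come from $H^{4j}(L_0,\partial L_0)\oplus H^{4j}(L_1,\partial L_1)$. So, with subscripts denoting restrictions,
$$z\cdot z'=\lambda_0^{-1}(z_0,z_0')-\lambda_1^{-1}(z_1,z_1').$$
Choose $x\in H^{4j}(X)$ such that $a-\rho x$ maps to zero in $G$, and use its restrictions in \eqref{eqq}. The two families then have the same $\gamma$. Their quadratic forms differ by $\frac12z\cdot z$ if $\rho=1$, and by $\frac12z\cdot(z+a-2x)$ if $\rho=2$. In each case this is an integer.
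\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(2) and (3)]
The conditions are sufficient by Lemma \ref{lemrealize}, since a homotopy equivalence with zero normal invariant is homotopic to a homeomorphism. For $j>1$ we have $H^3(P_1;\Z/2)=0$, so the homeomorphism may be taken to be $PL$ \cite{KiSi}. For $j=1$ the condition $2u=0$ gives $Q(P_1)_u=Q(P_1)$. Then $\theta$ is induced by a $PL$-homeomorphism, by Theorems \ref{thmstable} and \ref{thmhandle}(1).

Conversely, let $f$ be a homotopy equivalence inducing $\theta$, and form $X$ from handlebodies $L_0$ and $L_1$. Project the primary class of $X$ to $H^{4j}(X;\Z/m)$ and lift it to $a\in H^{4j}(X)$. Then $a|_{L_i}=\alpha_i+m\tilde u_i$ for some $\tilde u_i$. Let $u_i$ be the restriction of $\tilde u_i$ to $P_i$. By Lemma \ref{lemglue}, $\theta$ is an isometry $Q(P_0)_{u_0}\to Q(P_1)_{u_1}$. Hence it is an isometry $Q(P_0)\to Q(P_1)_u$, with $u=u_1-\theta u_0$.

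If $f$ is a homeomorphism, then $X$ is a topological manifold, and its tangent bundle has a primary class in $H^{4j}(X;\Pi)$. Project this to $\Pi_0$ using Lemma \ref{lemsummand}, and write the result as $a\mathbf x+a'\mathbf y$ with $a,a'\in H^{4j}(X)$. On $L_i$ it equals $\alpha_i\mathbf x$. So there are classes $\tilde u_i$ with
$$a|_{L_i}=\alpha_i+m\tilde u_i,\qquad a'|_{L_i}=-N\tilde u_i .$$
The previous argument applies to this choice of $a$. Restricting $a'$ to the common boundary gives $\theta(Nu_0)=Nu_1$, that is, $Nu=0$.
\end{proof}

\subsection{Topological manifolds in dimensions $7$ and $15$}
Let $j=1$ or $2$. Then $g=2j$, and $(m',N')$ is $(12,1)$ or $(60,7)$. Define $p:\Pi\to\Z$ and $o:\Pi\to\Z/g$ by
$$p(\mathbf x)=N',\qquad p(\mathbf y)=m',\qquad o(\mathbf x)=0,\qquad o(\mathbf y)=1.$$
Compare the description of $\Pi$ by Kramer and Stolz \cite{KrSt}.

\begin{Lemma}\label{lemall}
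Every highly connected topological $(8j-1)$-manifold $M$ is homeomorphic to $P[u]$ for some smooth $P$ and some $u$.
\end{Lemma}

\begin{proof}
Let $M^o$ be the complement of an open disc in $M$. Up to homotopy its cells of positive dimension have dimension $4j-1$ or $4j$, and $\pi_{4j-1}(B\Top)=0$. So its stable tangent bundle is determined by a class $\beta\mathbf x+u\mathbf y\in H^{4j}(M)\otimes\Pi$. Realize the normal invariant $-u$ of $M^o$ by the $\pi$-$\pi$ theorem. The new manifold has tangential class $\beta\mathbf x$, which is that of a vector bundle, so it is smoothable \cite{KiSi}. Its boundary is a homotopy sphere which bounds a $2$-connected $7$-manifold or a $6$-connected $15$-manifold, and such a sphere is standard \cite[\S1]{SZ}. Adding a disc gives a smooth manifold $P$ homotopy equivalent to $M$.
\end{proof}

In particular $M$ bounds a $(4j-1)$-connected topological manifold $L$, with tangential class $\tau\in H^{4j}(L;\Pi)$. Since $N'$ is odd and $m'$ is even, $p(\tau)$ is characteristic. We define
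$$Q^{\Top}(M)=\delta(H,\lambda,p(\tau)),\qquad o(M)=o(\tau)|_M\in G/gG .$$
For $j=1$, $o(M)$ is the Kirby--Siebenmann class. If two such coboundaries are glued along a homeomorphism, then $\tau$ extends over the union. So by Lemma \ref{lemglue} both invariants are well defined and are preserved by homeomorphisms. If $Q(P)=(G,q,\gamma)$, then \eqref{eqq} applied to $L[\tilde u]$ gives
\begin{equation}\label{eqtop}
Q^{\Top}(P[u])=\bigl(G,\,q,\,N'\gamma+\tfrac{m'}2u\bigr),\qquad o(P[u])=u\bmod g .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmC}]
Every family is $Q(P)$ for some $P$. Replacing $u$ by $u+gt$ in \eqref{eqtop} leaves $o$ unchanged and adds $\frac m2t$ to the third entry of the family. As $N'$ and $m/2$ are coprime, every pair of invariants occurs.

Suppose that $\theta$ preserves the invariants of $P_0[u_0]$ and $P_1[u_1]$, and use $\theta$ to identify the cohomology groups. Since $N'$ is odd, we can choose triples $(G,q,\gamma_i)$ representing $Q(P_i)$, with the same $q$, such that
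$$N'\gamma_0+\tfrac{m'}2u_0=N'\gamma_1+\tfrac{m'}2u_1 .$$
Write $u_1-u_0=gt$. Then $N'(\gamma_0-\gamma_1)=\frac m2t$. By coprimality there is $w\in G$ with $\gamma_0-\gamma_1=\frac m2w$ and $t=N'w$. Thus $Q(P_0)=Q(P_1)_w$. Lemma \ref{lemrealize} gives a homotopy equivalence $P_0\to P_1$ which induces $\theta$ and has normal invariant $Nw=u_1-u_0$. By the composition formula for normal invariants, $P_0[u_0]\to P_0\to P_1$ has normal invariant $u_1$. It is therefore equivalent to the structure $P_1[u_1]\to P_1$, and this gives a homeomorphism inducing $\theta$. Lemma \ref{lemall} completes the proof.
\end{proof}

\subsection{Linear $S^7$-bundles over $S^8$}
Let $P_{e,\alpha}$ be the total space of the $S^7$-bundle over $S^8$ with Euler number $e\ne0$ and stable class $\alpha\equiv e\bmod2$. Its disc bundle has quadratic function $(\Z,\langle e\rangle,\alpha)$. Since $G=\Z/e$ is finite, the family is determined by the function $q+b(\gamma,\cdot)$, which is $z\mapsto(z^2+\alpha z)/2e$. Theorem \ref{thmA} now gives the following analogue of the results of \cite{CE}.

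\begin{Corollary}
The manifolds $P_{e,\alpha_0}$ and $P_{e,\alpha_1}$ are homotopy equivalent if and only if there are integers $t$ and $u$ with
$$t^2\equiv1\bmod e,\qquad t^2+(\alpha_1+240u)t\equiv1+\alpha_0\bmod 2e .$$
They are homeomorphic if and only if $u$ can also be chosen so that $e$ divides $28u$.
\end{Corollary}

For example, the manifolds $P_{7,\alpha}$ are all homeomorphic, but they fall into four classes up to connected sum with homotopy spheres. In dimension $7$, by contrast, homeomorphic $2$-connected manifolds always differ by a homotopy sphere \cite{Cr}.

\end{document}
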